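\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Ell}{\mathcal Ell}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
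\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{McKay correspondence in integral elliptic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the McKay correspondence for elliptic classes with integer
coefficients. The identity of Borisov and Libgober is lifted from the
rational Chow group of a quotient to its Grothendieck group of coherent
sheaves. We also attach to a projective Kawamata log-terminal pair a class
in integral elliptic homology, and compute this class for a quotient from
the group action, at all primes. For a $p$-group and a supersingular curve
in characteristic $p$, the formula has no twisted sectors.
\end{abstract}

\maketitle

\section{Introduction}

McKay's observation on Kleinian singularities \cite{McKay} has grown into a
general principle: invariants of a crepant resolution $Z$ of a quotient
$X/G$ can be read off from the action of the finite group $G$. Its first
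global instance is the formula of Dixon, Harvey, Vafa and Witten \cite{DHVW},
$$
e(Z)=\frac1{|G|}\sum_{gh=hg}e(X^{g,h}),
$$
whose refinement to Hodge numbers is proved in \cite{Batyrev}. Among Chern
numbers, only those invariant under flops can obey such a principle. Totaro
\cite{Totaro} showed that these come from the complex elliptic genus, and he
related this fact to the search for fundamental classes of singular
varieties in elliptic homology.

The correspondence for the elliptic genus is due to Borisov and Libgober.
Let $G$ act effectively on a Kawamata log-terminal pair $(X,D)$, let
$\psi\colon X\to Y=X/G$ be the quotient map, and define $\Delta$ by
$K_X+D=\psi^*(K_Y+\Delta)$. Then \cite[Theorem 5.3]{BL2} states that
\begin{equation}\label{BL}
\psi_*\Ell_{orb}(X,D,G;z,\tau)=\Ell(Y,\Delta;z,\tau).
\end{equation}
The left side is an average over commuting pairs in $G$, and the right side
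is computed on a resolution of $Y$. Both lie in the Chow group of $Y$
tensored with a field of functions.

This identity has since been extended to torus actions \cite{Waelder1,MW},
to higher genera \cite{BL3}, to normal surfaces without strictly log
canonical points \cite{Waelder2}, and to compact complex manifolds
\cite{Double}. These results are also identities over fields of
characteristic zero, so they say nothing about torsion. The formulas
themselves require this, since they involve division by $|G|$ and the
denominators of the Todd class. In the absence of a finite group, elliptic
classes have been studied in torus-equivariant $K$-theory \cite{RW}, and
flops in algebraic elliptic cohomology \cite{LYZ}. Ando and French \cite{AF}
and Ganter \cite{Ganter} interpreted orbifold genera in Morava $E$-theory,
where they are elements of a torsion-free coefficient ring.

The goal of this paper is to prove \eqref{BL} over the integers, torsion
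included. This is done in Theorem \ref{main}, in two forms.

The first form is an identity of $q$-series with coefficients in the
Grothendieck group $G_0(Y)$ of coherent sheaves. For smooth $X$, $D=0$ and a
crepant resolution $f\colon Z\to Y$ with $\Delta=0$ it reads
\begin{equation}\label{introK}
Rf_*\Bigl(\prod_j\frac{\vartheta(y\ell_j)}{\vartheta_*(\ell_j)}\Bigr)
=\sum_{\{h\}}\Bigl(\psi_*\prod_{\lambda_j=0}
\frac{\vartheta(y\ell_j)}{\vartheta_*(\ell_j)}
\prod_{\lambda_j\ne0}y^{\lambda_j}
\frac{\vartheta(yq^{\lambda_j}\ell_j)}{\vartheta(q^{\lambda_j}\ell_j)}
\Bigr)^{C(h)},
\end{equation}
where
$$
\vartheta_*(\ell)=\prod_{m\ge1}(1-q^m\ell)(1-q^m\ell^{-1}),\qquad
\vartheta(\ell)=(1-\ell)\vartheta_*(\ell).
$$
The $\ell_j$ are the $K$-theoretic roots of $\Omega_Z$ on the left and of
$\Omega_X|_{X^h}$ on the right. The sum is over conjugacy classes, and $h$
acts on $\ell_j^{-1}$ by $\ee^{2\pi\ii\lambda_j}$ with $0\le\lambda_j<1$.
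The Riemann--Roch map, which kills torsion, turns the general version of
\eqref{introK} into \eqref{BL}.

Series in $q$ describe the Tate curve, and they miss torsion supported at
supersingular elliptic curves. The second form accounts for this torsion as
well. For projective $Y$, and for the homology theory $\bE$ of any elliptic
curve with a nowhere torsion point, we define a class
$\Ell^{\bE}(Y,\Delta)\in\bE_0(Y)$ and show that it is independent of the
resolution. When $\bE$ is the Morava $E$-theory of a supersingular curve in
characteristic $p$, we prove that
\begin{equation}\label{introE}
\Ell^{\bE}(Y,\Delta)=\sum_{\{g,h\}}\int_{[\widetilde X^{g,h}/C(g,h)]}\Theta .
\end{equation}
Here $\widetilde X$ is an equivariant resolution, $\Theta$ is an explicit
characteristic class, and the integral is the $K(2)$-local one used in
\cite{Ganter}. The sum runs only over classes of commuting pairs of order
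prime to $p$. The formulas \eqref{introE}, taken for all $p$, determine the
class for the universal curve over $\ZZ$. For a $p$-group a single term
remains.

{\bf Corollary \ref{pgroup}.}
Let a $p$-group $G$ act on a projective manifold $X$, with stabilizers acting
on tangent spaces with determinant one, and let $Z\to X/G$ be a crepant
resolution. Then $Z$ and the orbifold $[X/G]$, with their elliptic
orientations, have the same fundamental class in the supersingular elliptic
homology of $X/G$ at $p$.

We do not use the toroidal pushforward formula of \cite{BL2}. The first
ingredient of the proof is Harper's weak factorization for stacks
\cite{Harper,BR}, which connects $[\widetilde X/G]$ to a resolution of $Y$
by blowups and root constructions. The second is the description of each
step as a wall-crossing for a $\Gm$-action, as in \cite{Wlodarczyk}. We
compute the wall-crossing term integrally. It is the value of a universal
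expression in a torsion-free ring, and there it vanishes by the residue
theorem on an elliptic curve. The use of the residue theorem goes back to
\cite{BL1,Wang}, and it was combined with wall-crossing by Liu \cite{Liu}.

In Section \ref{sec.models} we introduce orbifold models of a pair. Section
\ref{sec.int} treats integration over orbifolds in Morava $E$-theory, and
Section \ref{sec.classes} defines the integral elliptic classes. The
wall-crossing formulas are derived in Section \ref{sec.wall}, and the main
theorem is proved in Section \ref{sec.main}. Section \ref{sec.appl} gives
consequences, including an extension to pairs that are not log-terminal.
Section \ref{sec.open} lists open questions. The two residue identities are
proved in the Appendix.

\section{Orbifold models of Kawamata log-terminal pairs}\label{sec.models}

Throughout, $X$ is a normal quasi-projective complex variety of dimension
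$n$, with an effective action of a finite group $G$. We are given an
invariant $\QQ$-divisor $D$, not necessarily effective, such that $K_X+D$ is
$\QQ$-Cartier. We define $\psi$, $Y$ and $\Delta$ as above. Except in Theorem
\ref{nonklt}, the pair $(X,D)$ is Kawamata log-terminal. By
\cite[Proposition 5.20]{KM}, so is $(Y,\Delta)$.

\begin{definition}
A \emph{model} of $(Y,\Delta)$ consists of a smooth separated
Deligne--Mumford stack $\cZ$, a proper birational morphism
$\pi\colon\cZ\to Y$, and a normal crossing divisor $E=\sum E_k$ with smooth
components, such that
$$
\pi^*(K_Y+\Delta)=K_\cZ+\sum_k(1-a_k)E_k .
$$
The rational numbers $a_k$ are positive. We allow $a_k=1$.
\end{definition}

A log resolution of $(Y,\Delta)$ is a model. So is $[\widetilde X/G]$, where
$\widetilde X$ is an equivariant log resolution of $(X,D)$ on which distinct
translates of any boundary component are disjoint. Such resolutions exist,
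see \cite[Section 3]{BL2}, and all our equivariant resolutions are of this
kind.

\begin{definition}
Let $\cW\subset\cZ$ be a smooth connected closed substack of codimension
$c\ge1$ having normal crossings with $E$. Let $r\ge1$, and assume that $r=1$
or $c=1$. The \emph{elementary modification} $\cZ'\to\cZ$ is the blowup of
$\cW$ if $r=1$, and the stack of $r$-th roots of $\cW$ if $c=1$.
\end{definition}

The stack $\cZ'$ is again a model. Its boundary consists of the reduced
preimage $E_0$ of $\cW$ and the proper transforms of the $E_k\neq\cW$. If $J$
is the set of $k$ with $E_k\supseteq\cW$, then
\begin{equation}\label{crepant}
a_0=r\Bigl(c-|J|+\sum_{k\in J}a_k\Bigr).
\end{equation}

\begin{proposition}\label{factor}
Any two models are connected by a chain of elementary modifications and
their inverses. If both are complete varieties, there is such a chain
consisting of blowups of varieties.
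\end{proposition}

\begin{proof}
Choose a dense open $U\subset Y$ over which both models are isomorphisms and
have no boundary. Apply principalization to the ideal of the complement of
$U$ in each model. It is functorial for \'etale maps
\cite[Theorem 3.35]{Kollar}, so it works on stacks, and its centers have
normal crossings with the boundary. We may thus assume that both boundaries
are the complement of $U$.

We now use \cite[Theorem 1.1]{Harper}, see also \cite[Theorem D]{BR}. It
concerns a proper birational map of smooth separated Deligne--Mumford stacks
in characteristic zero that is an isomorphism over an open substack $U$ with
simple normal crossing complements. Such a map factors into blowups, root
constructions and their inverses, all isomorphisms over $U$. At each stage
the complement of $U$ is a simple normal crossing divisor, the center is
smooth and has normal crossings with it, and there is a morphism to one of
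the two ends. In our situation every stage is therefore a model. For
varieties we use \cite[Theorem 0.3.1]{AKMW} instead.
\end{proof}

\section{Integration over orbifolds}\label{sec.int}

\begin{definition}
An \emph{elliptic datum} consists of an even periodic homotopy commutative
ring spectrum $\bE$, an elliptic curve $C$ over $R=\pi_0\bE$, an
identification of the formal group of $\bE$ with $\widehat C$, a coordinate
$x$ on $\widehat C$, and a point $\zeta\in C(R)$ whose nonzero multiples are
all disjoint from the zero section.

The datum is \emph{supersingular} if $R$ is a complete regular local ring of
dimension two, with algebraically closed residue field and maximal ideal
$\fm=(p,v_1)$. Here $p$ is a prime and $v_1$ lifts the Hasse invariant. In
this case $\bE$ is a Morava $E$-theory of height two.
\end{definition}

The \emph{universal datum} is obtained from the affine coordinate ring of
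the universal smooth Weierstrass curve over $\ZZ$ by inverting all division
polynomials. The point $\zeta$ is the tautological one, and $\bE$ is given by
Landweber's exact functor theorem \cite{Landweber}. No prime is invertible in
this ring.

The coordinate gives Thom classes and Euler classes ${\rm eu}(V)$ of complex
bundles, which we place in degree zero. By Mishchenko's formula, the
normalized invariant differential is $\omega=\sum_{j\ge0}[\PP^j]x^j\,dx$. For
a Laurent series $g(x)$ we write $\Res g$ for the coefficient of $x^{-1}dx$
in $g\,\omega$.

Fix a supersingular datum and a finite complex $Y$. By an \emph{orbifold} we
mean a quotient $\cX=[M/H]$ of a compact manifold by a compact Lie group
acting with finite stabilizers, with a stable complex structure on
$T\cX=TM/\fh$ and a map $M/H\to Y$. Put $\bE^0(\cX)=\bE^0(M_{hH})$. This is a
finite $R$-module, by induction on equivariant cells from the case of the
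classifying space of a finite group \cite{HKR}.

We recall the integral $\int_\cX\colon\bE^0(\cX)\to\bE_0(Y)$ for closed $\cX$
of even dimension, see \cite{Strickland,Ganter,Cheng,AMS}. The equivariant
Pontryagin--Thom map $S^0\to M^{-TM}$, the Thom class of $-T\cX$ and a class
$\alpha\in\bE^0(\cX)$ together give an element of
$\pi_0(\bE\wedge M_+\wedge S^{-\fh})^{hH}$. The norm map
$$
\bE\wedge(M_{hH})_+\longrightarrow(\bE\wedge M_+\wedge S^{-\fh})^{hH}
$$
is a $K(2)$-localization. For a single orbit this is the vanishing of
$K(2)$-local Tate spectra of finite groups \cite{HS}, and the general case
follows by induction on cells. Since $\bE\wedge Y_+$ is $K(2)$-local, our
element has an image in $\bE_0(Y)$. This image is $\int_\cX\alpha$.

The integral is independent of the presentation. Indeed, two presentations
are dominated by $M\times_\cX M'$, on which each of $H$ and $H'$ acts freely.
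The norm for $H\times H'$ is the composite of the two norms. For a free action
the norm is the Adams isomorphism, which matches the Pontryagin--Thom classes
of a manifold and of its quotient.

We use only the following properties. They hold for the equivariant
Pontryagin--Thom classes, and they pass to the integral because the norm is
natural in $M$.
\begin{enumerate}
\item[(I1)] The integral is $R$-linear, and it vanishes if $(\cX,\alpha)$ is
a boundary over $Y$.
\item[(I2)] If $\cX'\subset\cX$ is the zero locus of a transversal section of
a complex bundle $V$, then $\int_{\cX'}\alpha=\int_\cX\alpha\,{\rm eu}(V)$.
\item[(I3)] For a manifold, $\int_\cX\alpha$ is the image of
$\alpha\cap[\cX]$. For a closed stably complex manifold $Q$ of even dimension,
$\int_{\cX\times Q}\alpha\times\beta=\langle\beta,[Q]\rangle\int_\cX\alpha$.
\end{enumerate}

Let $\chi$ be the standard character of $S^1$, so that $x={\rm eu}(\chi)$. Let
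$N=\bigoplus_{w\ne0}N_w\otimes\chi^w$ be a bundle over a closed orbifold
$\cF$. Put $P(N)=[S(N)/S^1]$, where $S(N)$ is the sphere bundle. The outward
normal and the generator of the action identify $TP(N)\oplus\RR^2$ with
$T\cF\oplus N$, and this defines the stable complex structure. The next lemma
extends Quillen's formula for projective bundles \cite{Quillen} and the residue
formula for cyclic groups in \cite{Strickland}.

\begin{lemma}\label{quillen}
Let $O=\bE^0(\cF)$. Then ${\rm eu}(N)$ is invertible in the $\fm$-adic
completion of $O((x))$, and for $\alpha\in O[[x]]$ we have
$$
\int_{P(N)}\alpha=\int_\cF\Res\frac{\alpha}{{\rm eu}(N)} .
$$
If $\cF$ is a manifold and all weights are $\pm1$, this holds for every
elliptic datum, without completion.
\end{lemma}

\begin{proof}
A class in $O$ is a unit if it is a unit at every point. Hence the Chern
classes of the $N_w$ lie in the Jacobson radical of $O$, and they are
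nilpotent in the Artinian ring $O/\fm^kO$. Modulo these classes,
${\rm eu}(N)$ is a product of series $[w](x)$. Each of these is nonzero
modulo $\fm$, since the height is finite. Thus, modulo $\fm^k$, the Euler
class is a unit times a power of $x$, plus a nilpotent element. It follows
that $x^m\equiv\beta\,{\rm eu}(N)$ modulo $\fm^k$ for some $m\geq 1$ and some
$\beta\in O[[x]]$.

Let $N'=N\oplus\chi^{\oplus m}$. Inside $P(N')$, the tautological sections of
$\chi^{\oplus m}$ and of $N$ cut out $P(N)$ and $\cF\times\PP^{m-1}$
transversally. By (I1)--(I3), modulo $\fm^k\bE_0(Y)$,
\begin{align*}
\int_{P(N)}\alpha&=\int_{P(N')}\alpha x^m\equiv
\int_{P(N')}\alpha\beta\,{\rm eu}(N)=\int_{\cF\times\PP^{m-1}}\alpha\beta\\
&=\int_\cF\Res\frac{\alpha\beta}{x^m}\equiv
\int_\cF\Res\frac\alpha{{\rm eu}(N)} .
\end{align*}
Since $\bE_0(Y)$ is a finite $R$-module and $k$ is arbitrary, the formula
follows. In the last case of the lemma, the Chern classes are nilpotent and
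$[\pm1](x)$ is a unit times $x$. All the spaces above are then manifolds, and
all the congruences can be taken to be equalities.
\end{proof}

\section{Integral orbifold elliptic classes of pairs}\label{sec.classes}

Let $\Lambda$ be a topologically finitely generated profinite abelian group,
with character group $\Lambda^\vee$. For a model $\cZ$, let $\cZ^\Lambda$ be
the stack of points of $\cZ$ equipped with a continuous homomorphism from
$\Lambda$ to their automorphism group. It is smooth, and finite over $\cZ$. It
equals $\cZ$ if $\cZ$ is a variety, and
$$
[\widetilde X/G]^\Lambda=\coprod_{\{\varphi\colon\Lambda\to G\}}
[\widetilde X^\varphi/C(\varphi)],
$$
where $\varphi$ runs over conjugacy classes. A bundle pulled back to
$\cZ^\Lambda$ splits into eigenbundles. We say that the Chern roots of the
eigenbundle with character $e\in\Lambda^\vee$ have \emph{twist} $e$.

Both of our classes are characteristic classes of
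$$
V_\cZ=T_\cZ(-\log E)\oplus\bigoplus_k\cO(E_k).
$$
We give the roots of the first summand the \emph{exponent} $1$, and the root
of $\cO(E_k)$ the exponent $a_k$. A \emph{block} is the set of roots with a
given twist and exponent.

\subsection*{The class in $K$-theory}
Take $\Lambda=\widehat\ZZ$, so that $\Lambda^\vee=\QQ/\ZZ$ and $\cZ^\Lambda$
is the inertia stack. Let $A$ be the ring obtained from $\ZZ[y^a:a\in\QQ]$ by
inverting all $1-y^a$ with $a\neq0$. Expansion in powers of $y$ shows that
$G_0(Y)\otimes\ZZ[y^a:a\in\QQ]$ embeds in $G_0(Y)\otimes A$, so no torsion is
lost. For $a\ne0$, $t=y^a$ and $\lambda\in\QQ$ put
$$
\Phi_{a,\lambda}(\ell)=t^\lambda\,
\frac{\vartheta(tq^\lambda\ell)\,\vartheta_*(1)}
{\vartheta(q^\lambda\ell)\,\vartheta(t)}\cdot
\begin{cases}1-\ell,&\lambda\in\ZZ,\\ 1,&\lambda\notin\ZZ.\end{cases}
$$
Since $\vartheta(q\ell)=-\ell^{-1}\vartheta(\ell)$, this depends only on
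$\lambda$ modulo $\ZZ$. It is a power series in a root of $q$ with
coefficients in $A[\ell^{\pm1}]$, and $\Phi_{a,0}(1)=1$.

\begin{definition}
Let $\Phi(V_\cZ)=\prod_j\Phi_{a_j,\lambda_j}(\ell_j)$, where the $\ell_j^{-1}$
are the $K$-theoretic roots of $V_\cZ$ on $\cZ^\Lambda$, with exponents $a_j$
and twists $\lambda_j$. The product is symmetric in each block, so its
coefficients are $A$-linear combinations of vector bundles. We set
$$
\Ell^K(\cZ)=\Bigl(\frac{y^{-1/2}\vartheta(y)}{\vartheta_*(1)}\Bigr)^n
R\pi_*\Phi(V_\cZ),
$$
where $\pi$ now denotes the map $\cZ^\Lambda\to Y$. This is a series with
coefficients in $G_0(Y)\otimes A$.
\end{definition}

For $E=\emptyset$ we recover the two sides of \eqref{introK}, multiplied by
$y^{-n/2}$.

\begin{proposition}\label{compare}
Put $y=\ee^{2\pi\ii z}$ and $q=\ee^{2\pi\ii\tau}$. For a projective equivariant
resolution $\widetilde X\to X$, the Riemann--Roch map $G_0(Y)\to A_*(Y)_\QQ$
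sends $\Ell^K([\widetilde X/G])$ to the left side of \eqref{BL}. For a
projective log resolution $Z\to Y$, it sends $\Ell^K(Z)$ to the right side.
\end{proposition}

\begin{proof}
In $K$-theory $T=T(-\log E)+\sum_k(\cO(E_k)-\cO)$. Hence $\Phi(V_\cZ)$ is the
product of the $\Phi_{1,\lambda}$ over the roots of $T$ and of the ratios
$\Phi_{a_k,\epsilon_k}/\Phi_{1,\epsilon_k}$ evaluated at $\cO(-E_k)$, where
$\epsilon_k$ is the twist of $\cO(E_k)$. By the Lefschetz--Riemann--Roch theorem
\cite{BFQ}, the invariant direct image of a $C(h)$-bundle $\cV$ on
$\widetilde X^h$ is sent to the pushforward of
$$
\frac1{|C(h)|}\sum_{g\in C(h)}
\frac{ch(\cV)(g)\,td(\widetilde X^{g,h})}{ch(\lambda_{-1}N_g^*)(g)}
\cap[\widetilde X^{g,h}],
$$
where $N_g$ is the normal bundle of $\widetilde X^{g,h}$ in $\widetilde X^h$.
The theta function $\theta(u)$ of \cite{BL2} is a constant multiple of
$\ee^{\pi\ii u}\vartheta(\ee^{-2\pi\ii u})$. Substituting this and summing over
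conjugacy classes of $h$ gives \cite[Definition 3.2]{BL2}, with
$\delta_k=a_k-1$. The second statement is the case of the trivial group.
\end{proof}

\subsection*{The class in elliptic homology}
Assume that $X$ is projective. Fix an elliptic datum and an integer $\nu>0$
such that $\nu(K_Y+\Delta)$ is Cartier. Then $\nu a_k\in\ZZ$ on every model.

Given exponents $a_1,\dots,a_d$, let $X_1,\dots,X_d$ be the projections
$C^d\to C$, and put $S=\sum_j\nu a_jX_j$. Consider the relative divisor
$$
\sum_j\bigl([X_j=\nu a_j\zeta]-[X_j=0]\bigr)+[S=\zeta]-[S=2\zeta].
$$
The pullback under $S$ of a degree zero line bundle on $C$ is, up to a bundle
from the base, the exterior product of its $\nu a_j$-th powers. By Abel's
theorem, the line bundle of our divisor therefore comes from the base. So there
is a unique rational function $F(X_1,\dots,X_d)$ with this divisor such that
$x(X_1)\cdots x(X_d)F$ equals $1$ at the origin. It is symmetric in variables
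with equal exponents. Setting $X_j=0$ in $x(X_j)F$ gives the function for the
remaining variables.

For a supersingular datum, let $\Lambda^\vee$ be the group of torsion points of
$C(R)$ of order prime to $p$, and let $\Lambda$ be its dual. After a choice of
basis, a homomorphism $\Lambda\to G$ is a commuting pair of elements of order
prime to $p$. For any other datum we take $\Lambda$ trivial and consider only
models that are varieties.

\begin{definition}
Let the roots of $V_\cZ$ on a component of $\cZ^\Lambda$ have Euler classes
$x_j$, exponents $a_j$ and twists $e_j\in C(R)$. Regard $x_j$ as a point of
$\widehat C$, and put
$$
\Theta(V_\cZ)=F(e_1+x_1,\dots,e_d+x_d)\prod_{e_j=0}x_j,\qquad
\Ell^{\bE}(\cZ)=\int_{\cZ^\Lambda}\Theta(V_\cZ)\in\bE_0(Y).
$$
\end{definition}

A nonzero $e_j$ is disjoint from the zero section, and $\sum\nu a_je_j$ is
disjoint from $2\zeta$. So $\Theta$ is a power series over $R$. It is symmetric
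in each block, and hence defines a characteristic class. Trivial summands with
trivial twist do not affect it. The integral is defined because $\cZ$, having
trivial generic stabilizer, is the quotient of its unitary frame bundle by
$U(n)$, and $\cZ^\Lambda$ is representable over $\cZ$.

\begin{remark}
Over $\CC$, with $z=\nu\zeta$ and $x$ the flat coordinate,
$$
F=\frac{\theta(S-\zeta)\theta(-2\zeta)}{\theta(S-2\zeta)\theta(-\zeta)}
\prod_j\frac{\theta(X_j-a_jz)\theta'(0)}{\theta(X_j)\theta(-a_jz)} .
$$
The product over $j$ is the normalized integrand of \cite{BL2}. On a model, $S$
is the class of the line bundle $\cO(-\nu(K_Y+\Delta))$. So the first factor is a
unit pulled back from $Y$, and it is $1$ if this bundle is trivial. It serves to
make $F$ algebraic. Compare the treatment of the two-variable genus in \cite{AFG}.
\end{remark}

\section{Elementary modifications as wall-crossings}\label{sec.wall}

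Fix an elementary modification $\cZ_+\to\cZ_-=\cZ$, and let $\mathcal I$ be the
ideal of its center $\cW$. With the convention $\mathcal I^j=\cO$ for $j\le0$, put
$$
B=\Spec_\cZ\bigoplus_{m\in\ZZ}\mathcal I^{\lceil m/r\rceil}.
$$
Take \'etale coordinates $w_1,\dots,w_n$ on $\cZ$, adapted to $E$, with
$\mathcal I=(w_1,\dots,w_c)$. Then $B$ has coordinates
$s,u_1,\dots,u_c,w_{c+1},\dots,w_n$, where $w_i=s^ru_i$ for $i\le c$. In
particular $B$ is smooth. The group $\Gm$ scales $s$ with weight $-1$ and the
$u_i$ with weight $r$, and its fixed locus is $\cW$. For $B_-=\{s\ne0\}$ and
$B_+=\{u\ne0\}$ we have $[B_\pm/\Gm]=\cZ_\pm$.

Let $\widetilde E_0=\{s=0\}$, and let $\widetilde E_k$ be the closure of the
preimage of $E_k$ in $B_-$. These divisors have normal crossings. We use them to
define the equivariant bundle $V_B$ and its exponents as before, with $a_0$ given
by \eqref{crepant}.

For $e\in\Lambda^\vee$, let $\Lambda$ act on $B\times_\cZ\cZ^\Lambda$ by the
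product of the tautological action and $e\colon\Lambda\to\Gm$. Denote the fixed
locus by $B^e$. It is smooth, and its $\Gm$-fixed locus is $\cF=\cW^\Lambda$ for
every $e$. Let $N^e$ be the normal bundle of $\cF$ in $B^e$. It is zero for all but
finitely many $e$. An automorphism of a point of $[B_\pm/\Gm]$ consists of an
automorphism of its image in $\cZ$ and an element of $\Gm$ that together fix the
point. Hence
\begin{equation}\label{sectors}
\cZ_\pm^\Lambda=\coprod_{e\in\Lambda^\vee}\cZ_\pm^e,\qquad
\cZ^e_\pm=[B^e_\pm/\Gm].
\end{equation}

\begin{lemma}\label{restrict}
{\rm(a)} On $B_\pm$, the bundle $V_B$ differs from $V_{\cZ_\pm}$ by extensions
with trivial equivariant line bundles, compatibly with exponents.

{\rm(b)} On $\cW$, the roots of $V_B$ of nonzero weight are the roots of the
normal bundle of $\cW$ in $B$. One of them is $\chi^{-1}$, with exponent $a_0$.
The others have the form $L_i\otimes\chi^r$ for $1\le i\le c$, and their exponents
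$b_i$ satisfy $a_0=r(b_1+\dots+b_c)$.
\end{lemma}

\begin{proof}
On $B_\pm$ the generator of the action spans a trivial subbundle of
$T_B(-\log\widetilde E)$. The quotient is the logarithmic tangent bundle of
$\cZ_\pm$. Each $\widetilde E_k$ either descends to the corresponding boundary
component or misses $B_\pm$. This proves (a).

On $\cW$ we have $\cO(\widetilde E_0)=\chi^{-1}$, and
$\cO(\widetilde E_k)=\cO(E_k)\otimes\chi^r$ for $k\in J$. The other divisors have
weight zero. The part of $T_B(-\log\widetilde E)$ of nonzero weight is spanned by
the $\partial/\partial u_i$ for which $u_i=0$ is not a boundary component. It is
the kernel of $N_{\cW/\cZ}\to\bigoplus_{k\in J}\cO(E_k)$ tensored with $\chi^r$,
and it has rank $c-|J|$. Now (b) follows from \eqref{crepant}.
\end{proof}

In $K$-theory we write $\xi=\chi^{-1}$. We denote by $\CT_0$ and $\CT_\infty$ the
constant terms of the expansions of a rational function at $\xi=0$ and
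$\xi=\infty$. The following argument with local cohomology is familiar from
variation of quotients, see \cite{HL}.

\begin{proposition}\label{wallK}
For an equivariant vector bundle $\cV$ on $B^e$, we have in $G_0(Y)$
$$
R\pi_*(\cV|_{\cZ^e_+})-R\pi_*(\cV|_{\cZ^e_-})
=R\pi_*(\CT_0-\CT_\infty)\frac{\cV|_\cF}{\lambda_{-1}(N^e)^*},
$$
where $\pi$ stands for each of the maps to $Y$.
\end{proposition}

\begin{proof}
We first push forward to $\cZ^\Lambda$, over which $B^e$ is affine. The direct
image from $\cZ^e_\pm$ is the invariant part of the direct image from $B^e_\pm$.
Its class is the invariant part of the direct image from $B^e$, minus that of the
local cohomology along the complement of $B^e_\pm$.

Write $N^e=N_+\oplus N_-$ according to the sign of the weight. The complement
$\{u=0\}$ of $B^e_+$ is the total space of $N_-$ over $\cF$. It is smooth, and its
normal bundle restricts to $N_+$ on $\cF$. The local cohomology along it is
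concentrated in degree ${\rm rk}\,N_+$. Filter it by the order of the pole, and
then by powers of the ideal of $\cF$. The graded pieces are
$$
\cV|_\cF\otimes\det N_+\otimes{\rm Sym}^iN_+\otimes{\rm Sym}^jN_-^*,
\qquad i,j\ge0.
$$
Both $N_+$ and $N_-^*$ involve only negative powers of $\xi$. So the invariant
part is coherent and its filtration is finite. With the sign
$(-1)^{{\rm rk}\,N_+}$, the sum of the pieces is the expansion of
$\cV|_\cF/\lambda_{-1}(N^e)^*$ at $\xi=\infty$. In the same way, the local
cohomology along $\{s=0\}$ gives the expansion at $\xi=0$. Subtracting gives the
formula.
\end{proof}

In elliptic homology we use the cobordism between reduced spaces, as in \cite{GGK}.

\begin{proposition}\label{wallE}
Let $Y$ be projective. Assume that the datum is supersingular, or else that $\cZ$
is a variety and $r=1$. For a Borel $S^1$-equivariant class $\alpha$ of degree zero
on $B^e$,
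$$
\int_{\cZ^e_+}\alpha-\int_{\cZ^e_-}\alpha
=\int_\cF\Res\frac{\alpha|_\cF}{{\rm eu}(N^e)} .
$$
\end{proposition}

\begin{proof}
Average the local functions $\sum|u_i|^2$ over the local groups, and glue them by
a partition of unity on $\cZ$ to a function $\|u\|^2$ on $B$. Put
$\mu=\|u\|^2-|s|^2$. The product $|s|^{2r}\|u\|^2$ is a function on the compact
orbifold $\cZ$, so $\mu$ is proper. Off the fixed locus, $\mu$ has positive
derivative along the orbits of $\RR_{>0}$. The level $\mu=\pm1$ meets every such
orbit in $B_\pm$ exactly once, and lies in $B_\pm$.

Remove from $\{|\mu|\le1\}\subset B^e$ a small invariant tubular neighborhood of
$\cF$, and divide by $S^1$. The result is a compact orbifold over $Y$, with a stable
complex structure induced by $TB^e$. Its boundary is $\cZ^e_+-\cZ^e_--P(N^e)$. On
the first two parts the stable complex structure is the usual one, because the
generators of the actions of $\RR_{>0}$ and $S^1$ span a trivial complex line. Now
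apply (I1) and Lemma \ref{quillen}. If $\cZ$ is a variety and $r=1$, the circle acts
freely off $\cF$, so the cobordism is a manifold and the argument works for any
datum.
\end{proof}

\section{Main theorem}\label{sec.main}

\begin{theorem}\label{main}
Let $(X,D)$ be a Kawamata log-terminal pair with an effective action of a finite
group $G$, and let $(Y,\Delta)$ be the quotient pair. Let $\widetilde X$ be an
equivariant log resolution of $(X,D)$, and let $Z$ be a log resolution of
$(Y,\Delta)$.

{\rm(a)} The class $\Ell^K(\cZ)$ is the same for all models. In particular,
$$
\Ell^K([\widetilde X/G])=\Ell^K(Z)
$$
as series with coefficients in $G_0(Y)\otimes A$.

{\rm(b)} Let $X$ be projective. For every elliptic datum, the class
$\Ell^{\bE}(Y,\Delta):=\Ell^{\bE}(Z)\in\bE_0(Y)$ is independent of $Z$. For a
supersingular datum it equals $\Ell^{\bE}(\cZ)$ for every model. In particular,
$$
\Ell^{\bE}([\widetilde X/G])=\Ell^{\bE}(Y,\Delta).
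$$

{\rm(c)} Let $X$ be projective. For the universal datum, $\Ell^{\bE}(Y,\Delta)$ is
the only element of $\bE_0(Y)$ that maps to $\Ell^{\bE'}([\widetilde X/G])$ under
every base change to a supersingular datum $\bE'$.
\end{theorem}

\begin{proof}
By Proposition \ref{factor}, for (a) and (b) it suffices to compare the two sides of
an elementary modification. We use the notation of Section \ref{sec.wall}.

(a) For each $\kappa\in\QQ/\ZZ$ form the equivariant class $\Phi(V_B)$ on
$B^\kappa$. By Lemma \ref{restrict}(a) it restricts to $\Phi(V_{\cZ_\pm})$ on
$\cZ_\pm^\kappa$. In view of \eqref{sectors} and Proposition \ref{wallK}, it is enough
to show that
\begin{equation}\label{goalK}
\sum_\kappa(\CT_0-\CT_\infty)\frac{\Phi(V_B)|_\cF}{\lambda_{-1}(N^\kappa)^*}=0
\end{equation}
on each component of $\cF$.

Let $\lambda_i$ be the twist of $L_i$ on this component. Put $\ell_i=L_i^{-1}$,
$t_i=y^{b_i}$ and $t_0=y^{a_0}$. By Lemma \ref{restrict}(b) we have
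$t_0=(t_1\cdots t_c)^r$. In the sector $\kappa$, the roots $\chi^{-1}$ and
$L_i\otimes\chi^r$ have twists $-\kappa$ and $\lambda_i+r\kappa$. Those with
integral twist are the roots of $N^\kappa$. Thus the denominator in \eqref{goalK}
cancels exactly the factors $1-\ell$ that the definition of $\Phi$ attaches to the
roots of nonzero weight. The monomial $t_0^{-\kappa}\prod t_i^{\lambda_i+r\kappa}$
does not depend on $\kappa$, and neither do the factors of the roots of weight zero.
So the fraction in \eqref{goalK} is a class independent of $\kappa$ and $\xi$,
multiplied by $\Psi(q^\kappa\xi)$, where
\begin{equation}\label{Psi}
\Psi(\xi)=\frac{\vartheta(t_0\xi^{-1})}{\vartheta(\xi^{-1})}
\prod_{i=1}^c\frac{\vartheta(t_iq^{\lambda_i}\ell_i\xi^r)}
{\vartheta(q^{\lambda_i}\ell_i\xi^r)} .
\end{equation}
By Lemma \ref{resK}, the sum $\sum_\kappa(\CT_0-\CT_\infty)\Psi(q^\kappa\xi)$
vanishes over $\ZZ$ when the $\ell_i$ are independent variables. Each term is
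symmetric in each block. Substitution of the actual bundles is a ring homomorphism on
such symmetric Laurent polynomials, and \eqref{goalK} follows.

(b) Form $\Theta(V_B)$ on each $B^e$. By Lemma \ref{restrict}(a), \eqref{sectors} and
Proposition \ref{wallE}, it is enough to show that
\begin{equation}\label{goalE}
\sum_{e\in\Lambda^\vee}\Res\frac{\Theta(V_B)|_\cF}{{\rm eu}(N^e)}=0
\end{equation}
on each component of $\cF$. Let $X_j=e_j+x_j$ correspond to $L_j$ for $j\le c$, and
to the roots of $V_B$ of weight zero for $c<j\le d$. Treat the $x_j$ as variables,
and consider the following function of $\eta\in C$ over $R[[x_1,\dots,x_d]]$:
$$
g(\eta)=F(-\eta,\,X_1+r\eta,\dots,X_c+r\eta,\,X_{c+1},\dots,X_d)
\prod_{j>c,\ e_j=0}x_j .
$$
As in (a), the Euler class ${\rm eu}(N^e)$ cancels the factors attached to the roots of
nonzero weight and trivial twist. So the fraction in \eqref{goalE} is $g(e+x)$.

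The coefficient of $\eta$ in $S$ is $\nu(-a_0+r\sum b_i)$, which is zero by Lemma
\ref{restrict}(b). Thus $S$ is independent of $\eta$ and disjoint from $2\zeta$. The
polar divisor of $g$ is therefore at most $[\eta=0]+\sum_{i\le c}[r\eta=-X_i]$. Lemma
\ref{resE} gives $\sum_e\Res g(e+x)=0$ in $R[[x_1,\dots,x_d]]$. Each term is symmetric
in each block. Substitution of Chern classes is continuous, as we saw in the proof of
Lemma \ref{quillen}, so it commutes with $\Res$. This proves \eqref{goalE}.

(c) The class of a resolution is compatible with base change, so it has the stated
property by (b). It remains to show that a nonzero $\gamma\in\bE_0(Y)$ survives some
supersingular base change.

By Landweber's filtration and exact functor theorems \cite{Landweber}, $\bE_0(Y)$ has a
finite filtration with quotients of the form $R$, $R/p$ or $R/(p,v_1)$. The higher
invariant prime ideals generate the unit ideal of $R$, since an elliptic curve has
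height at most two. The rings $R$ and $R/p$ are domains. The ring $R/(p,v_1)$ is
nonzero, and it is reduced by Igusa's theorem \cite[12.4.3]{KaM}. Consider the image of
$\gamma$ in the quotient for the first step of the filtration that contains it. This
image stays nonzero after localization at some minimal prime $\mathfrak p$ of some ideal
$(p,v_1)$, and hence so does $\gamma$.

The ring $R_{\mathfrak p}$ is regular, with parameters $p$ and $v_1$. It has a flat local
extension $R'$ that is complete and Noetherian, has the same parameters, and has
algebraically closed residue field. This defines a supersingular datum with
$\bE'_0(Y)=\bE_0(Y)\otimes_RR'$. By faithful flatness over $R_{\mathfrak p}$, the image of
$\gamma$ is nonzero.
\end{proof}

\begin{remark}
By Proposition \ref{compare}, part (a) implies \eqref{BL}. Supersingularity enters part (b)
through Lemma \ref{resE}. All $p$-power torsion points of $C$ lie in its formal group, so
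the corresponding poles are already counted by the integral. This is why elements of
$p$-power order need no twisted sectors.
\end{remark}

\section{Crepant resolutions and arbitrary pairs}\label{sec.appl}

In the next two corollaries $X$ is smooth, $D=0$, every stabilizer acts on the tangent
space with determinant one, and $f\colon Z\to Y$ is a crepant resolution. Then $\Delta=0$,
we take $\nu=1$, and both $Z$ and $[X/G]$ are models with empty boundary. With all twists
trivial, $\Theta(T)$ is a power series with constant term $1$. So multiplication by it is a
change of orientation, and we call the result the \emph{elliptic orientation}.

\begin{corollary}\label{pgroup}
Let $X$ be projective and let $G$ be a $p$-group. For every supersingular datum of residue
characteristic $p$,
$$
f_*\bigl(\Theta(T_Z)\cap[Z]\bigr)=\int_{[X/G]}\Theta(T_X)\qquad\text{in }\bE_0(X/G).
$$
\end{corollary}

\begin{proof}
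Every continuous homomorphism $\Lambda\to G$ is trivial. Apply Theorem \ref{main}(b).
\end{proof}

\begin{remark}
A homomorphism from $\pi_1(Y)$ to a finite group $\Gamma$ carries our classes to
$\bE_0(B\Gamma)$. Their reduced parts are torsion analogs of the higher elliptic genera of
\cite{BL3}, and Theorem \ref{main} applies to them. They can be nonzero and still invisible
in $K$-theory. For example, let $Y$ be a curve of genus one, $p$ an odd prime, and
$\Gamma=H_1(Y;\ZZ/p)$. We then get the toral class, whose annihilator in the universal
theory is $(p,v_1)$ by \cite{RaW}.
\end{remark}

Every coefficient of \eqref{introK} is a relation between coherent sheaves. We record one
that does not come from the $\chi_y$-genus. Recall that the age of $h$ along a component of
$X^h$ is $\sum\lambda_j$.

\begin{corollary}
In $G_0(X/G)$ we have
$$
[Rf_*T_Z]=[(\psi_*T_X)^G]-\sum_{(h,W)}(-1)^{{\rm codim}\,W}
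\bigl[(\psi_*\det N_{W/X})^{C(h,W)}\bigr].
$$
The sum is over $G$-orbits of pairs $(h,W)$, where $W$ is a component of $X^h$ of age one,
and $C(h,W)$ is the stabilizer of the pair.
\end{corollary}

\begin{proof}
Take the coefficient of $qy^{-1}$ in \eqref{introK}. The left side gives $-Rf_*T_Z$, and the
term $h=1$ gives $-(\psi_*T_X)^G$. On a component of age $\alpha\ge1$ we must use at least
$\alpha+1$ of the factors $1-y^{-1}q^{m-\lambda_j}\ell_j^{-1}$ with $m\ge1$. If one of them
has $m>1$ or $\lambda_j=0$, the total power of $q$ exceeds $1$. Otherwise this power is at
least $(\alpha+1)-\alpha=1$. Equality holds exactly when the codimension is $\alpha+1$ and
all normal roots are used. This means that $h^{-1}$ has age one, and the contribution is then
$(-1)^{{\rm codim}\,W}\det N_{W/X}$. It remains to replace $h$ by $h^{-1}$.
\end{proof}

Finally we drop the log-terminality assumption, at the cost of a parameter. The device is the
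one used by Veys for stringy zeta functions \cite{Veys}. Let $\rho\colon Y'\to Y$ be a
projective birational morphism with $Y'$ normal. Let $L$ be a $\QQ$-Cartier divisor on $Y'$
with nonzero order along every divisor over $Y$ of log discrepancy zero. The reduced boundary
of a log resolution is always such a divisor. Consider the models over $Y'$ whose boundary
supports the pullback of $L$. Give $\cO(E_k)$ the exponent $a_k+\sigma\,{\rm ord}_{E_k}L$,
where $\sigma$ is a variable, and let the exponents in the definition of $A$ range over
$\QQ\oplus\QQ\sigma$.

\begin{theorem}\label{nonklt}
With these conventions, Theorem \ref{main}{\rm(a)} holds with no assumption on the
singularities of $(X,D)$. If $D$ has coefficients in $[0,1]$, and $(X,D)$ is Kawamata
log-terminal wherever it is log canonical, there is a canonical choice of $Y'$ and $L$ that is
compatible with quotients.
\end{theorem}

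\begin{proof}
The proof of Proposition \ref{factor} applies over $Y'$. The new exponents are nonzero and
satisfy \eqref{crepant}. Nothing else about them was used in the proof of (a).

For the second statement let $Y'$ be the log canonical modification \cite{OX}. It is
characterized as follows: if $\Delta'$ is the proper transform of $\Delta$ plus the reduced
exceptional divisor, then $(Y',\Delta')$ is log canonical and $K_{Y'}+\Delta'$ is
$\rho$-ample. Put $L=\rho^*(K_Y+\Delta)-K_{Y'}-\Delta'$. This divisor is exceptional and $-L$ is
$\rho$-ample, so $L$ is effective and its support is the exceptional locus. A divisor along which
$L$ has order zero is thus centered in the log canonical locus of $(Y,\Delta)$, and so has
positive log discrepancy. By \cite[Proposition 5.20]{KM}, the normalization of $Y'$ in the
function field of $X$ is the log canonical modification of $(X,D)$, and $L$ pulls back to the
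corresponding divisor there.
\end{proof}

If the two resolutions used have no vanishing log discrepancy, we may set $\sigma=0$. We then
obtain \eqref{BL} for these resolutions with its original formulas. For surfaces, a
correspondence beyond the log-terminal case was proved in \cite{Waelder2}.

\section{Open questions}\label{sec.open}

Theorem \ref{main}(c) determines the universal class from the action one prime at a time. We have
not constructed the orbifold class over the universal ring by a single formula. Equivariant
elliptic cohomology should provide one. By the theorem, any such construction that is compatible
with the supersingular integrals satisfies the McKay correspondence.

We have worked only with complex orientable theories. It is natural to ask whether the classes and
the identity between them lift to a theory over topological modular forms, which has further
torsion at the primes $2$ and $3$.

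Part (a) of the main theorem is algebraic, while part (b) is topological. A common refinement would
live in algebraic cobordism with elliptic coefficients, as in \cite{LYZ}. It would require an
algebraic substitute for the $K(2)$-local integral.

\section{Appendix. Two residue lemmas}

\begin{lemma}\label{resK}
Let $r\ge1$ and $\lambda_1,\dots,\lambda_c\in\QQ$. Let $t_i$ and $\ell_i$ be variables, put
$t_0=(t_1\cdots t_c)^r$, and define $\Psi$ by \eqref{Psi}. Expand each $\Psi(q^\kappa\xi)$ in powers
of $q$, and apply $\CT_0$ and $\CT_\infty$ to the coefficients. Then
$$
\sum_{\kappa\in\QQ/\ZZ}(\CT_0-\CT_\infty)\Psi(q^\kappa\xi)=0
$$
as a series over $\ZZ[t_i^{\pm1},\ell_i^{\pm1}]$. Only finitely many terms are nonzero.
\end{lemma}

\begin{proof}
The relation $\vartheta(q\ell)=-\ell^{-1}\vartheta(\ell)$ gives
$\Psi(q\xi)=t_0\prod t_i^{-r}\,\Psi(\xi)=\Psi(\xi)$. The coefficients of $\Psi(q^\kappa\xi)$ are
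Laurent polynomials over $\ZZ$ divided by a common denominator. This denominator is the product of
$1-\xi^{-1}$, if $\kappa\in\ZZ$, and of the $1-\ell_i\xi^r$ with $\lambda_i+r\kappa\in\ZZ$. For all but
finitely many $\kappa$ it equals $1$, and then $\CT_0=\CT_\infty$.

It suffices to check the identity for complex values with $|t_i|=|\ell_i|=1$ and $0<q<1$. The
expansion then converges on circles close to the unit circle on either side. The terms $\CT_0$ and
$\CT_\infty$ are the averages of $\Psi(q^\kappa\xi)$ over the inner and the outer circle. Their
difference is minus the sum of the residues of $\Psi(\xi)\,d\xi/\xi$ on $|\xi|=q^\kappa$. Every pole of
$\Psi$ lies on such a circle. The total is therefore minus the sum of all residues of a meromorphic
form on $\CC^*/q^\ZZ$, which is zero.
\end{proof}

\begin{lemma}\label{resE}
Fix an elliptic datum. Let $P=R[[x_1,\dots,x_d]]$ and $X_i=e_i+x_i\in C(P)$, with
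$e_i\in\Lambda^\vee$. If the datum is supersingular, let $r\ge1$ and
$\mathfrak a=(\fm,x_1,\dots,x_d)$. Otherwise let $r=1$ and $\mathfrak a=(x_1,\dots,x_d)$. Let $g$ be a
global section of $\cO(\Pi)$ on $C_P$, where $\Pi=[\eta=0]+\sum_{i\le c}[r\eta=-X_i]$. Then
$$
\sum_{e\in\Lambda^\vee}\Res g(e+x)=0,
$$
where the expansions are taken in the $\mathfrak a$-adic completion of $P((x))$.
\end{lemma}

\begin{proof}
We may work over $P/\mathfrak a^k$. We claim that $\Pi$ is then supported on finitely many of the
pairwise disjoint sections $e\in\Lambda^\vee$. In the second case $\Lambda^\vee=0$, and $\Pi$ is supported
on the zero section. In the first case its support consists of torsion points of the closed fiber. Their
orders are prime to $p$ because that fiber is supersingular, so they lift uniquely to $\Lambda^\vee$.

Thus $g\,\omega$ is regular away from these sections and has poles of finite order along them. Its residue
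along $e$ is $\Res g(e+x)$, since $\omega$ is translation invariant. The sum of the residues vanishes by the
residue theorem. This theorem holds over any ring, by base change from the universal Weierstrass curve with
disjoint marked points, whose base is a domain.
\end{proof}

\end{document}
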